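\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem*{mainthm}{Main theorem}
\newtheorem*{corol}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cR{\mathcal R}\def\fm{\mathfrak m}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Generic smooth diffeomorphisms\\ commute with no flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On any closed connected manifold $M$, the diffeomorphisms in a residual subset
of $\Diff^\infty(M)$ preserve no non-zero smooth vector field. Their
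centralizers therefore contain no flow, and every locally compact subgroup of
these centralizers is discrete. This is the infinitesimal form of Smale's
centralizer conjecture in the $C^\infty$ topology. The proof makes no
assumption on the dynamics and uses no closing lemma.

\medskip
\noindent{\bf Key words:} centralizer, continuous symmetries, $C^\infty$-generic properties.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed connected manifold of dimension $d\geq 1$. The symmetries
of $f\in\Diff^r(M)$ form its \emph{centralizer}
$$C(f)=\{g\in\Diff^r(M): g\circ f=f\circ g\},$$
which is called \emph{trivial} if it consists of the iterates of $f$. For
$r=\infty$, the one-parameter subgroups of $C(f)$ are the flows of the smooth
vector fields $X$ with $f_*X=X$. These vector fields form the Lie algebra of
$C(f)$; they are the continuous symmetries of $f$.

\begin{ques}[Smale \cite{Sm}]\label{q.smale}
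Is the set of diffeomorphisms with trivial centralizer dense in $\Diff^r(M)$?
Is it residual? Does it contain a dense open set?
\end{ques}

The answers are known for $r=1$. Palis \cite{Pa} showed that a $C^1$-generic
diffeomorphism does not embed in a flow, and Bonatti, Crovisier and Wilkinson
\cite{BCW} showed that its centralizer is trivial. In the other direction,
Bonatti, Crovisier, Vago and Wilkinson \cite{BCVW} found, on every manifold, a
$C^1$-open set in which the diffeomorphisms commuting with a flow are dense.
For $r\geq2$, Kopell \cite{Ko} settled the case of the circle. In higher
dimension the published results assume some hyperbolicity: see
\cite{PY1,PY2,Fi} for Axiom~A systems and \cite{Bu} for partially hyperbolic
ones.

Two obstacles stand in the way of a general result in the $C^\infty$ topology.
\begin{itemize}
\item No general closing lemma is available, so one cannot count on periodic
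orbits, where symmetries are usually tested.
\item There is a loss of derivatives. A perturbation must be $C^s$-small with
$s$ arbitrarily large, while the symmetry to be excluded is controlled only in
a fixed $C^r$ norm. The symmetry can thus adapt to the perturbation.
\end{itemize}
We overcome both for continuous symmetries.

\begin{mainthm}
For any closed connected manifold $M$, there is a residual subset
$\cR\subset\Diff^\infty(M)$ such that no $f\in\cR$ preserves a non-zero smooth
vector field.
\end{mainthm}

\begin{corol}
Let $f\in\cR$. Any locally compact group acting continuously and faithfully on
$M$ by elements of $C(f)$ is discrete. In particular, $f$ commutes with no
non-trivial flow and is not the time one map of a flow.
\end{corol}

In general ``residual'' cannot be replaced by ``open and dense''. Indeed,
Turaev \cite{Tu} found $C^\infty$-open sets of surface diffeomorphisms in which
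the maps with a disc of periodic points are dense, and such maps preserve many
vector fields. Note also that the main theorem does not exclude discrete
symmetries, so it does not answer Question~\ref{q.smale} in full for
$r=\infty$ (see Section~\ref{ss.questions}).

The main theorem follows from a perturbation result, which says that any
continuous symmetry can be broken by sliding along its own orbits.

\begin{theo}\label{t.break}
There is an integer $r$, depending only on $d$, with the following property.
Let $f\in\Diff^\infty(M)$ preserve a smooth vector field $X\neq0$ with flow
$(\phi_t)$. Then there are $\varepsilon>0$ and smooth functions
$t_n\colon M\to\RR$, tending to $0$ in the $C^\infty$ topology, such that none
of the diffeomorphisms
$$x\longmapsto \phi_{t_n(x)}(f(x))$$
preserves a $C^r$ vector field $V$ with $\|V-X\|_{C^r}\leq\varepsilon$.
\end{theo}

The field $V$ need not be parallel to $X$, and nothing is known about the
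dynamics transverse to $X$. The proof combines two different arguments,
according to the speed at which orbits come back to a flow box of $X$.

If they come back slowly, then volume must be contracted both in the past and
in the future. Each of the two contractions leaves few possibilities for the
jets of $V$, and a local perturbation makes the past and the future
incompatible (Section~\ref{s.recurrence}). The model for this mismatch is the
Mather invariant of the interval \cite{Ko,Ma,BCVW}.

If they come back quickly, we replace $f$ by $\phi_\tau\circ f$, with $\tau$
chosen so that some orbit resonates with a rapid oscillation in the flow box
(Section~\ref{s.resonance}). Tiny kicks then add up along this orbit. The
component of $V$ transverse to $X$ can compensate only a finite-dimensional
space of such sums, and a slight detuning of $\tau$ produces too many of them
(Section~\ref{s.breaking}).

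Several ingredients are borrowed. The Baire argument is of the kind used in
\cite{BCW}. Averaging over a rotation parameter is a classical device for
linear cocycles \cite{He,Av}. Generalized Wronskians are used as in Diophantine
approximation \cite{Ro}. The induction on scales in Section~\ref{s.resonance}
is an elementary $L^2$ relative of those in \cite{BD}, and the dyadic estimates
of Section~\ref{s.breaking} follow the pattern of the Rademacher--Menshov
inequality and of \cite{Yo,CK}.

\section{Reduction to a problem in a flow box}

\subsection{Proof of the main theorem and of its corollary}

\begin{proof}[Proof of the main theorem from Theorem~\ref{t.break}]
Let $(Y_i)$ be a dense sequence in the space of smooth vector fields. Let
$K_{ij}$ be the $C^r$-closure of the set of smooth $V$ with
$\|V-Y_i\|_{C^{r+1}}\leq1/j$. It is compact in the $C^r$ topology. Hence the
set $E_{ij}$ of diffeomorphisms preserving some element of $K_{ij}$ is closed
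in $\Diff^\infty(M)$. Let $\cR$ be the complement of the union of the
boundaries of the $E_{ij}$. It is residual.

Suppose that $f\in\cR$ preserves a smooth $X\neq0$, and let $\varepsilon$ be
given by Theorem~\ref{t.break}. Choose $i,j$ with
$\|X-Y_i\|_{C^{r+1}}\leq1/j\leq\varepsilon/2$. Then $f$ belongs to $E_{ij}$,
hence to its interior. This contradicts Theorem~\ref{t.break}.
\end{proof}

\begin{proof}[Proof of the corollary]
A locally compact group acting continuously and faithfully by smooth
diffeomorphisms on a connected manifold is a Lie group, and its action is
smooth \cite[Chapter~V]{MZ}. Its Lie algebra consists of smooth vector fields
preserved by $f$, so it is zero. Likewise, a continuous one-parameter subgroup
of $C(f)$ is generated by a smooth invariant vector field, so it is trivial.
Finally, the identity map is not in $\cR$.
\end{proof}

\subsection{Preparation of the flow box}

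The integer $r$ will be specified in Section~\ref{ss.jets}. In the rest of the
paper we assume that the conclusion of Theorem~\ref{t.break} fails for some
pair $(f,X)$, and we look for a contradiction.

After multiplying $X$ by a constant, we can find an open set $U$ and
coordinates $y=(y_1,\dots,y_d)$, defined near its closure, in which
$U=(-3,3)^d$ and $X=\partial/\partial y_1$. We write
$B_\rho=[-\rho,\rho]^d\subset U$, and denote by $V^1,\dots,V^d$ the components
of a vector field on $U$. Derivatives are measured in a fixed finite atlas, and
in the chart $y$ at points of $B_1$.

For $\tau\in\RR$ and a $C^1$-small smooth function $\psi$ supported in $B_1$,
set
$$f_\tau=\phi_\tau\circ f,\qquad h_\psi(x)=\phi_{\psi(x)}(x).$$
Since $f$ commutes with the flow,
$f_\tau\circ h_\psi(x)=\phi_{\tau+\psi(x)}(f(x))$. Our assumption therefore
provides an integer $s>r$ and constants $\tau_0\in(0,1)$,
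$C_0\geq\|X\|_{C^r}$ such that:

\begin{description}
\item[(P)] \emph{If $|\tau|\leq\tau_0$ and $\|\psi\|_{C^s}\leq\tau_0$, then
$f_\tau\circ h_\psi$ preserves a $C^r$ vector field $V$ satisfying
$V^1\geq1/2$ on $U$, $\|V\|_{C^r}\leq C_0$ and $\|h_{\psi*}V\|_{C^r}\leq C_0$.}
\end{description}

The letters $c,C$ denote positive constants. They may depend on all these data,
but not on $\tau$, nor on the parameters $\rho$ and $\xi$ introduced below.

\section{Fast recurrence in the flow box}\label{s.recurrence}

Our first goal is to show that (P) forces orbits to return in polynomial time.
Let $c_0=2^{-d}/20$.

\begin{prop}\label{p.recurrence}
There is $A>0$ such that, for every small $\rho$ and every $|\tau|\leq\tau_0$,
the set of points $x\in B_\rho$ satisfying $f_\tau^k(x)\in B_\rho$ for some
$0<|k|\leq\rho^{-A}$ has measure at least $c_0\Leb(B_\rho)$.
\end{prop}

We take $A$ large, to be fixed in Section~\ref{ss.endrec}, and set
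$N=\rho^{-A}$. Assume that the conclusion fails for some $\tau$ and some very
small $\rho$. Let $Y$ be the set of $x\in B_\rho$ such that
$f_\tau^k(x)\notin B_\rho$ for $0<|k|\leq N$. Then
$\Leb(Y)\geq(1-c_0)\Leb(B_\rho)$.

\subsection{Contraction along the orbits that do not return}

\begin{lemm}\label{l.contraction}
There is $Y'\subset Y$ with $\Leb(Y')\geq(1-2c_0)\Leb(B_\rho)$ such that, for
each $x\in Y'$ and each sign, there is an iterate $F=F_x^\pm=f_\tau^{\pm k}$,
with $1\leq k\leq N$, satisfying:
\begin{enumerate}
\item $|DF(x)e|\leq N^{-1/(2d)}$ for some unit vector $e$;
\item $\|D^jF(x)\|\leq C_jN^{6j}$ and $\|D^j(F^{-1})(F(x))\|\leq C_jN^{6j}$ for
all $j\geq1$.
\end{enumerate}
\end{lemm}

\begin{proof}
We treat the sign $+$. The sets $f_\tau^k(Y)$, $1\leq k\leq N$, are pairwise
disjoint. The Jacobians $J_k$ of the $f_\tau^k$ thus satisfy
$\int_Y\sum_{k\leq N}J_k\leq C$. So $\sum_{k\leq N}J_k(x)\leq N^{1/4}$ outside
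a subset of $Y$ of measure $CN^{-1/4}$, which is $o(\rho^d)$ if $A>4d$. For
such an $x$, some $J_k(x)$ is at most $CN^{-3/4}$, so item 1 holds for some
$k\leq N$. Take the first such $k$.

For $0\leq i\leq k$, let $x_i=f_\tau^i(x)$ and $A_i=Df_\tau^i(x)$. The smallest
singular value of $A_i$ is at least $cN^{-1/(2d)}$, and
$|\det A_i|\leq CN^{1/4}$. Hence $\|A_i\|$ and $\|A_i^{-1}\|$ are at most $N$.
With $\ell=N^{-5}$, the germs
$$u\longmapsto\ell^{-1}A_{i+1}^{-1}\big(f_\tau(x_i+\ell A_iu)-x_{i+1}\big)$$
are tangent to the identity at $0$. Their derivatives of order $j\geq2$ are at
most $C_j\ell^{j-1}N^{j+1}\leq C_jN^{-2}$. Jets of order $j$ form a Lie group,
so the composition $G$ of these $k\leq N$ germs, and its inverse, have
derivatives bounded by constants $C_j$. Since
$F(x+\ell u)=x_k+\ell A_kG(u)$, item 2 follows.
\end{proof}

Let $\cA^\pm$ be the set of vector fields $V$ with $\|V\|_{C^r}\leq C_0$ such
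that, for every $x\in Y'$, the derivatives of order at most $r$ of
$(F_x^\pm)_*V$ at $F_x^\pm(x)$ are bounded by $C_0$. Both sets contain $X$. We
will show that they have few jets.

\subsection{Wronskians}

Fix $m_0\geq1$ and let $n_0=\binom{m_0+d}{d}$. The \emph{Wronskian} of $n_0$
functions $u_a$ of $d$ variables is $\det(\partial^\beta u_a)$, where $\beta$
runs over the multi-indices with $|\beta|\leq m_0$.

\begin{lemm}\label{l.wronski}
Given $m\geq1$, set $q=n_0m+m_0$ and $D_0=m_0(m+1)^{d-1}$. There is an integer
$\mu=\mu(d,m_0,m)$ with the following property. Let $\cF$ be a bounded family
of $q$-jets of functions at $0\in\RR^d$. Assume that the Wronskian of any $n_0$
elements of $\cF$ has its derivatives of order at most $n_0m$ bounded by
$\eta\leq1$. Then the $m$-jets of the elements of $\cF$ lie within
$C\eta^{1/\mu}$ of a linear subspace of dimension at most $D_0$. Here $C$
depends only on $d,m_0,m$ and the bound on $\cF$.
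\end{lemm}

\begin{proof}
Suppose first that $u_0,\dots,u_{D_0}$ have linearly independent $m$-jets.
Order the monomials by degree and then lexicographically, and call
\emph{initial} the smallest monomial of a series. The span of the $u_a$
contains $D_0+1$ elements with distinct initial monomials $y^\alpha$,
$|\alpha|\leq m$.

Write $y^\beta\partial^\beta y^\alpha=[\alpha]_\beta\,y^\alpha$. The functions
$\alpha\mapsto[\alpha]_\beta$, $|\beta|\leq m_0$, form a basis of the
polynomials of degree at most $m_0$. A non-zero polynomial of this kind has at
most $D_0$ zeros in $\{0,\dots,m\}^d$. Hence $n_0$ of our exponents $\alpha_a$
satisfy $\det([\alpha_a]_\beta)\neq0$. If $W$ is the Wronskian of the
corresponding elements, then $y^{\sum\beta}W$ has initial monomial
$y^{\sum\alpha_a}$, of degree at most $n_0m$. By multilinearity, the Wronskian
of some $n_0$ of the $u_a$ has a non-zero derivative of order at most $n_0m$.

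On the space of $(D_0+1)$-tuples of $q$-jets, let $\mathcal W$ be the sum of
the squares of all these derivatives of Wronskians, and let $\mathcal G$ be the
Gram determinant of the $m$-jets. These are polynomials, and we have shown that
$\mathcal W=0$ implies $\mathcal G=0$. \L ojasiewicz's inequality
\cite[Corollary~2.6.7]{BCR} then gives $\mathcal G^{\mu_0}\leq C\mathcal W$ on
the unit ball, for some integer $\mu_0$. By homogeneity, the $m$-jets of any
$D_0+1$ elements of $\cF$ span a volume at most $C\eta^{1/\mu_0}$.

Now choose elements of $\cF$ one after the other, as long as possible, each
with $m$-jet at distance more than $C'\eta^{1/\mu}$ from the span of the
previous ones, where $\mu=\mu_0(D_0+1)$. If $C'$ is large, the process stops
after at most $D_0$ choices.
\end{proof}

We also use two standard consequences of the Remez inequality \cite{BG}. They
concern polynomials $P$ of bounded degree on a cube of unit size.
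\begin{description}
\item[(R1)] The coefficients of $P$ are bounded by $C\sup_E|P|$, for any set
$E$ of relative measure at least $1/2$.
\item[(R2)] For some $c>0$, the set $\{|P|<c\sup|P|\}$ has relative measure at
most $1/10$.
\end{description}

\subsection{The jets of the elements of $\cA^\pm$}\label{ss.jets}

We now fix the constants that depend only on $d$. Set $\Theta_1=1$ and, for
$1\leq b\leq d$,
$$m_b=2d(6d+\Theta_b+1),\qquad\Theta_{b+1}=12d+12m_b+2\Theta_b+1.$$
Let $m_0=\max_b m_b$. Choose $m$ so large that
$$d\,m_0(m+1)^{d-1}\leq n_1/4,\qquad\text{where }n_1=\binom{m-1+d}{d}.$$
Take $q$ and $\mu$ from Lemma~\ref{l.wronski}, and define
$$r=\max(q,\,2\mu m\Theta_{d+1}).$$

\begin{lemm}\label{l.jets}
There is $p\in B_{\rho/2}$ such that, for each sign, the $m$-jets at $p$ of the
elements of $\cA^\pm$ lie within $CN^{-1/(2\mu)}$ of a linear subspace of
dimension at most $n_1/4$.
\end{lemm}

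\begin{proof}
Let $\delta=N^{-1/(2\mu m)}$, so that $\delta^r\leq N^{-\Theta_{d+1}}$. If
$A>2\mu m$, then $\delta$ is much smaller than $\rho$. By the choice of $c_0$,
there is a cube $B'\subset B_{\rho/2}$, with side between $\delta$ and
$2\delta$, in which $Y'$ has relative measure at least $9/10$.

By \emph{rescaled} coordinates on $B'$ we mean $(y-y_0)/\delta$, where $y_0$ is
the center of $B'$. We write $\|\cdot\|_*$ for the $C^r$ norm on $B'$ in these
coordinates. By Taylor's formula, a function $w$ with bounded $C^r$ norm on
$B_1$ is within $C\delta^r$, for $\|\cdot\|_*$, of a polynomial of degree less
than $r$. In particular,
\begin{equation}\label{e.interp}
\|w\|_*\leq C\big(\sup\nolimits_{B'}|w|+\delta^r\big).
\end{equation}
We fix a sign and omit it from the notation.

\medskip
\noindent\emph{Step 1: reduction to scalar functions.}
Let $\gamma_b$ be the supremum, over $B'$ and over all $b$-tuples of elements
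of $\cA$, of the absolute values of their $b\times b$ minors. Set
$\gamma_{d+1}=0$. We have $\gamma_1\geq1$. Let $b$ be the largest index with
$\gamma_b\geq N^{-\Theta_b}$.

Choose $V_1,\dots,V_b\in\cA$ and a minor $\Delta$ of these fields with
$\sup_{B'}|\Delta|\geq\gamma_b/2$. For $V\in\cA$, let $\Delta_i(V)$ be the same
minor with $V_i$ replaced by $V$. Then
\begin{equation}\label{e.cramer}
\Delta\,V=\sum_{i=1}^b\Delta_i(V)\,V_i+R,
\end{equation}
where each component of $R$ is zero or, up to sign, a minor of order $b+1$. By
\eqref{e.interp}, $\|R\|_*\leq CN^{-\Theta_{b+1}}$.

Let $\cF$ be the family of the functions $\Delta_i(V)/\gamma_b$, for $V\in\cA$
and $1\leq i\leq b$. It contains $\Delta/\gamma_b$. It is bounded for
$\|\cdot\|_*$, and each of its elements is within $CN^{-1}$ of a polynomial of
degree less than $r$. By (R2), for a suitable $c$, the set
$Z=\{|\Delta|\geq c\gamma_b\}$ has relative measure at least $9/10$ in $B'$.

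\medskip
\noindent\emph{Step 2: a linear relation at each point $x\in Y'\cap Z$.}
Let $F$ and $e$ be given by Lemma~\ref{l.contraction}. Since
$\|DF(x)^{-1}\|\leq CN^6$, there is a coordinate $b$-form near $F(x)$ whose
pull-back $\Omega$ by $F$ is such that the function
$\varphi=\Omega(V_1,\dots,V_b)/\Delta$ satisfies
$|\varphi(x)|\geq cN^{-6d}$. Putting $V$ or $R$ in the $i$-th slot, we get from
\eqref{e.cramer}
\begin{equation}\label{e.omega}
\varphi\,\Delta_i(V)=\Omega(V_1,\dots,V,\dots,V_b)-
\Omega(V_1,\dots,R,\dots,V_b)/\Delta .
\end{equation}
We differentiate this identity $m_b$ times at $t=0$ along the curve
$$\Gamma(t)=F^{-1}\big(F(x)+t\,DF(x)e\big).$$

The first term on the right of \eqref{e.omega} is a minor of the pushed-forward
fields, evaluated on the line $F(x)+t\,DF(x)e$. By the definition of $\cA$, it
contributes at most $CN^{-m_b/(2d)}$.

For the second term, we bound the derivatives of order $j$ at $x$ in the
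coordinates $y$. They are at most $CN^{6d+6j}$ for $\Omega$, at most
$CN^{j-\Theta_{b+1}}$ for $R$, and at most $CN^{j+\Theta_b}$ for $1/\Delta$.
Moreover $|\Gamma^{(j)}(0)|\leq CN^{6j}$. So the second term contributes at
most $CN^{6d+12m_b+\Theta_b-\Theta_{b+1}}$.

Consider the linear form
$$\Lambda_x(u)=\frac{d^{m_b}}{dt^{m_b}}\Big|_{t=0}(\varphi u)(\Gamma(t))$$
on rescaled $m_0$-jets at $x$. Testing it on $\langle e,y-x\rangle^{m_b}$ shows
that its norm is at least $c|\varphi(x)|$. Hence, for every $u\in\cF$,
$$\frac{|\Lambda_x(u)|}{\|\Lambda_x\|}\leq CN^{6d+\Theta_b}
\Big(N^{-m_b/(2d)}+N^{6d+12m_b+\Theta_b-\Theta_{b+1}}\Big)\leq CN^{-1}.$$

\medskip
\noindent\emph{Step 3: conclusion.}
Let $W$ be the Wronskian, in the rescaled coordinates, of any $n_0$ elements of
$\cF$. By Step 2, $|W|\leq CN^{-1}$ on $Y'\cap Z$, a set of relative measure at
least $8/10$. Also, $W$ is within $CN^{-1}$ of a polynomial of bounded degree,
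in the rescaled $C^{r-m_0}$ norm. By (R1), all rescaled derivatives of $W$ of
order at most $r-m_0$ are $O(N^{-1})$ on $B'$.

Choose $p$ in the intersection of the two sets $Z$ given by the two signs. By
Lemma~\ref{l.wronski}, the rescaled $m$-jets of $\cF$ at $p$ lie within
$CN^{-1/\mu}$ of a subspace of dimension at most $m_0(m+1)^{d-1}$. Now write
\eqref{e.cramer} as
$$V=\sum_{i=1}^b\frac{\Delta_i(V)}{\gamma_b}\cdot\frac{\gamma_bV_i}{\Delta}
+\frac R\Delta .$$
At $p$, the fixed fields $\gamma_bV_i/\Delta$ have bounded rescaled $m$-jets,
and that of $R/\Delta$ is $O(N^{-1})$. So the rescaled $m$-jets of $\cA$ lie
within $CN^{-1/\mu}$ of a subspace of dimension at most $n_1/4$. Going back to
the coordinates $y$ costs a factor $\delta^{-m}=N^{1/(2\mu)}$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p.recurrence}}\label{ss.endrec}

Let $\chi$ be a smooth function supported in the interior of $B_1$ and equal to
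$1$ on $B_{2/3}$. For any polynomial $P$ of degree less than $m$, with
coefficients in $[-\rho^{s+1},\rho^{s+1}]$, let
$$\psi(y)=\chi(y/\rho)\,(y_1-p_1)\,P(y-p).$$
Then $\|\psi\|_{C^s}\leq C\rho$. Let $V$ be given by (P), and set $V^-=V$ and
$V^+=h_{\psi*}V$.

We have $f_{\tau*}V^+=V^-$, and $V^+=V^-$ outside $B_\rho$. Therefore, for
$x\in Y$ and $1\leq k\leq N$, the germ of $(f_\tau^{\pm k})_*V^\pm$ at
$f_\tau^{\pm k}(x)$ is the germ of $V$. This shows that $V^\pm\in\cA^\pm$.

The first component of the relation $V^+=h_{\psi*}V^-$ reads
$$V^{-,1}\,\partial_1\psi=V^{+,1}(y_1+\psi,y_2,\dots,y_d)-V^{-,1}
-\sum_{i\geq2}V^{-,i}\,\partial_i\psi .$$
Moreover $\psi$ vanishes on $\{y_1=p_1\}$, and $V^{-,1}(p)\geq1/2$.
Differentiating repeatedly, one computes the $m$-jet of $\psi$ at $p$, hence
$P$, as a fixed polynomial function of the $m$-jets of $V^\pm$ at $p$ and of
$1/V^{-,1}(p)$. So $P$ is a uniformly Lipschitz function of this pair of jets.

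Let $\eta=N^{-1/(2\mu)}$. By Lemma~\ref{l.jets}, these pairs of jets can be
covered by $C\eta^{-n_1/2}$ sets of diameter $C\eta$. The same is then true of
the polynomials $P$, which fill a cube of dimension $n_1$. Comparing volumes
gives
$$\rho^{(s+1)n_1}\leq C\eta^{n_1/2}=C\rho^{An_1/(4\mu)}.$$
Fix $A$ larger than $4d$, $2\mu m$ and $4\mu(s+1)$. The inequality is then
false for small $\rho$, and the proposition is proved. \qed

\section{Existence of a resonant orbit}\label{s.resonance}

From now on $\xi$ is a large parameter, the frequency of the perturbation. The
goal of this section is Proposition~\ref{p.resonant}. It provides an orbit
along which an oscillatory sum is very large and, up to a logarithm, dominates
all related sums.

\subsection{Counting the passages through the flow box}

For $z\in M$ and $(k,t)\in\ZZ\times\RR$, write $z(k,t)=\phi_t(f^k(z))$. A
\emph{passage} is a set $\{k\}\times I$, where $I$ is a connected component of
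$\{t:z(k,t)\in U\}$. On a passage, the point $z(k,t)$ moves at unit speed along
a segment parallel to the $y_1$-axis. Given $z$ and an integer $n\geq1$, set
$$\fm(\sigma,T)=\sum_{|k|\leq n}\Leb\{t\in[-T,T]:z(k,t)\in B_\sigma\}.$$

\begin{lemm}\label{l.count}
There are $z$, $n$, $\sigma\in[\xi^{-1/5},\xi^{-1/10}]$ and $T\in[n,\xi^C]$
such that
$$\fm(\sigma,T)\geq\xi^{2s}T\qquad\text{and}\qquad
\fm(4\sigma,4T)\leq C\,\fm(\sigma,T).$$
\end{lemm}

\begin{proof}
Apply Proposition~\ref{p.recurrence} with $\rho=\xi^{-2s-2}$. By Fubini's
theorem, there is $z\in B_\rho$ such that, for a set of $\tau\in[-1,1]$ of
measure at least $c$, one has $z(k,k\tau)\in B_\rho$ for some
$0<|k|\leq\rho^{-A}$. Hence
$$\sum_{0<|k|\leq\rho^{-A}}\frac1{|k|}
\Leb\{t\in[-|k|,|k|]:z(k,t)\in B_\rho\}\geq c .$$
Grouping the values of $|k|$ dyadically, we find $n\leq2\rho^{-A}$ such that
$\fm(\rho,n)\geq cn/\log\xi$.

Let $\sigma_0=\xi^{-1/5}$. A passage that meets $B_\rho$ spends time $2\rho$ in
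$B_\rho$ and time $2\sigma_0$ in $B_{\sigma_0}$. So
$$\fm(\sigma_0,2n)\geq(\sigma_0/\rho)\,\fm(\rho,n)\geq n\xi^{2s+1}.$$
The numbers $\fm(4^j\sigma_0,4^j\cdot2n)$, for $1\leq4^j\leq\xi^{1/10}$, form a
non-decreasing sequence in $[1,\xi^C]$ with at least $c\log\xi$ terms. Two
consecutive terms therefore have ratio at most $C$. The first of them gives
$\sigma$ and $T$.
\end{proof}

We fix $z,n,\sigma,T$ as in the lemma and write $\fm=\fm(\sigma,T)$.

\subsection{Oscillatory sums along lines}

A \emph{line} is a function $L(k)=t+k\tau$. The points $x_k=z(k,L(k))$ then
form an orbit of $f_\tau$. Let $\omega\colon\RR\to[0,1]$ be smooth, equal to
$1$ on $[-1,1]$ and supported in $[-3/2,3/2]$. We equip the space of lines with
the measure
$$d\lambda=\omega(t/2T)\,\omega(3\tau/\tau_0)\,dt\,d\tau .$$
Lemma~\ref{l.count} gives
\begin{equation}\label{e.mass}
\int\#\{|k|\leq n:x_k\in B_\sigma\}\,d\lambda\geq c\,\fm,\qquad
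\int\#\{|k|\leq n:x_k\in B_{2\sigma}\}\,d\lambda\leq C\,\fm .
\end{equation}

Let $\chi\colon\RR^d\to[0,1]$ be smooth, equal to $1$ on $B_1$ and supported in
the interior of $B_2$. Fix a bounded integer $P\geq1$ such that
$n(\xi\sigma)^{-P}\leq1/\xi$; this is possible since $\xi\sigma\geq\xi^{4/5}$.
For $|\beta|\leq P$, define
$$G_\beta(y)=(\partial^\beta\chi)(y/\sigma)\,e^{i\xi y_1},$$
extended by zero to $M$. We also regard $G_\beta$ as a function on
$\ZZ\times\RR$, through the map $(k,t)\mapsto z(k,t)$. The sum that we want to
make large is
$$S(L)=\sum_{|k|\leq n}c_k,\qquad\text{where }c_k=G_0(x_k).$$

The transverse dynamics enters only through the following space. For
$v\in T_zM$, the components of the vector $D_z(\phi_t\circ f^k)v$ are constant
on each passage. Let $\cE$ be the complex vector space of functions on the
union of the passages spanned by all these components and by the constant $1$.
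Its dimension is at most
$$D=d^2+1 .$$
For $e\in\cE$, the product $G_\beta e$ is extended by zero outside the
passages.

Given a set $J\subset\ZZ$, a line $L$ and a real number $K\geq0$, let
$\cB_K(J,L)$ be the set of $e\in\cE$ such that $|e(k,t)|\leq1$ whenever
$$k\in J,\qquad|t-L(k)|\leq K\xi^{-1/2}\qquad\text{and}\qquad
z(k,t)\in B_{2\sigma}.$$
Define
$$N_K(J,L)=\max_{|\beta|\leq P}\ \sup_{e\in\cB_K(J,L)}
\Big|\sum_{k\in J}(G_\beta e)(k,L(k))\Big| .$$
For finite $J$ this is a bounded Borel function of $L$.

Let $H=\lceil\xi^{1/4}\rceil$, and let $K_0$ be the least integer with
$H^{K_0}\geq2n+1$. It is bounded independently of $\xi$. A \emph{dyadic
interval} is a set $\ZZ\cap[i2^j,(i+1)2^j)$ with $i\in\ZZ$ and $j\geq0$. We set
$$Q(L)=\xi^{2s}+\sum_{I\subset[-n,n]\text{ dyadic}}N_{K_0}(I,L)^2 .$$

\begin{prop}\label{p.resonant}
There is a line $L$, with slope $|\tau|\leq\tau_0/2$, such that
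$$|S(L)|^2\geq c\,Q(L)/\log\xi .$$
\end{prop}

\subsection{Orthogonality and induction on scales}

The first lemma says that the phases at two different times are independent.

\begin{lemm}\label{l.ortho}
Let $k\neq l$ be integers in $[-n,n]$. Let $w$ be a smooth function on the
space of lines. Assume that, in the coordinates $(L(k),L(l))$, its derivative
of order $j$ in the first variable is $O(\xi^{3j/4})$ for every $j\geq0$. Let
$e$ belong to $\cB_0(\{k,l\},L)$ for all $L\in\supp w$. Then, for every $j$,
$$\Big|\int w\,(G_\beta e)(k,L(k))\,\overline{(G_\beta e)(l,L(l))}\,d\lambda\Big|
\leq C_j\,\xi^{-j}\,\Leb(\supp w\cap\supp\lambda).$$
\end{lemm}

\begin{proof}
Fix $L(l)$ and let $L(k)$ vary. Then $\tau$ varies at speed $1/|k-l|\leq1$, and
$t$ at speed $|l|/|k-l|\leq T$. So the density of $\lambda$ has bounded
derivatives with respect to $L(k)$. On each passage, $e$ is constant, and the
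integrand is $e^{i\xi L(k)}$ times a compactly supported amplitude. As
$1/\sigma\leq\xi^{1/5}$, the derivative of order $j$ of this amplitude is
$O(\xi^{3j/4})$. Integrate by parts $4j$ times.
\end{proof}

The difficulty in estimating $N_K$ is that the best $e$ depends on the line. We
handle it by freezing $\cB_K$ at each of a bounded number of scales.

\begin{lemm}\label{l.scales}
For every integer $0\leq K\leq K_0$, every interval of integers
$J\subset[-n,n]$ with at most $H^K$ elements, and every $j$,
$$\int N_K(J,L)^2\,d\lambda\leq
C\int\#\{k\in J:x_k\in B_{2\sigma}\}\,d\lambda+C_j\xi^{-j}.$$
\end{lemm}

\begin{proof}
This is clear for $K=0$. For $K\geq1$, let $a=\min J$. Cut $J$ into at most $H$
consecutive intervals $J_i$, each with $H^{K-1}$ elements except that the last
may be shorter.

Use $(L(a),L(a+H^K))$ as coordinates on the space of lines. Take a smooth
partition of unity $(w)$ whose supports are squares of side $\xi^{-1/2}/2$ with
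bounded overlap, and whose derivatives of order $j$ are $O(\xi^{j/2})$.

Fix one function $w$ and a line $L_0\in\supp w$. Any $L\in\supp w$ is within
$\xi^{-1/2}/2$ of $L_0$ on $J$. Hence, for every $i$,
$$\cB_K(J,L)\subset\cB_{K-1/2}(J,L_0)\subset\cB_{K-1}(J_i,L).$$
The middle set is the unit ball of a seminorm on $\cE$. Choosing a basis of
maximal volume modulo its kernel, we find at most $D$ elements $e_\nu$ of this
ball such that every element of the ball is $\sum a_\nu e_\nu$, with
$|a_\nu|\leq1$, plus an element of the kernel. The kernel does not contribute
to our sums. So, for $L\in\supp w$,
$$N_K(J,L)^2\leq D\sum_{\nu,\beta}\Big|\sum_i\Sigma_i^{\nu,\beta}(L)\Big|^2,
\qquad\text{where }
\Sigma_i^{\nu,\beta}(L)=\sum_{k\in J_i}(G_\beta e_\nu)(k,L(k)).$$
Furthermore $|\Sigma_i^{\nu,\beta}(L)|\leq N_{K-1}(J_i,L)$.

Let $k\in J_i$ and $l\in J_{i'}$ with $|i-i'|\geq2$. When $L(k)$ varies and
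$L(l)$ is fixed, $L(a)$ and $L(a+H^K)$ vary at speed at most $H$. So $w$
satisfies the hypothesis of Lemma~\ref{l.ortho}, and the corresponding cross
terms are negligible. For $|i-i'|=1$ we use
$2|\Sigma_i\Sigma_{i'}|\leq|\Sigma_i|^2+|\Sigma_{i'}|^2$. Now integrate against
$w\,d\lambda$ and sum over $w$. Since $n$ and $\Leb(\supp\lambda)$ are at most
$\xi^C$, we obtain, for every $j$,
$$\int N_K(J,L)^2\,d\lambda\leq
C\sum_i\int N_{K-1}(J_i,L)^2\,d\lambda+C_j\xi^{-j}.$$
The lemma follows by induction, because $K_0$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.resonant}]
Lemma~\ref{l.ortho} with $w=1$ and $e=1$, together with \eqref{e.mass}, gives
$\int|S|^2\,d\lambda\geq c\,\fm$. Each integer belongs to at most $C\log\xi$
dyadic intervals contained in $[-n,n]$. So Lemma~\ref{l.scales},
\eqref{e.mass} and Lemma~\ref{l.count} give
$$\int Q\,d\lambda\leq CT\xi^{2s}+C\,\fm\log\xi\leq C\,\fm\log\xi .$$
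Comparing the two integrals yields a suitable line in $\supp\lambda$.
\end{proof}

\section{Breaking the symmetry along the resonant orbit}\label{s.breaking}

We fix the line $L$ given by Proposition~\ref{p.resonant}, with slope $\tau$,
and write $Q=Q(L)\geq\xi^{2s}$. The notation $u\lesssim v$ means
$u\leq C(\log\xi)^Cv$. Intervals are intervals of integers. We call $k$ a
\emph{visit} if $x_k\in B_{2\sigma}$; note that $c_k=0$ if $k$ is not a visit.

The next proposition is our second use of (P). It says that the partial sums of
$(c_k)$, and those of all its slow modulations, are close to one and the same
finite-dimensional space.

\begin{prop}\label{p.rank}
Let $J=[a,b)\subset[-n,n]$ be non-empty and let $\nu\in\{0,\dots,D\}$. There is
$e_\nu\in\cE$ such that the sums
$$S^\nu_k=\sum_{a\leq j<k}e^{i\nu(j-a)/|J|}\,c_j$$
satisfy $|S_k^\nu-e_\nu(k,L(k))|\lesssim\sigma\sqrt Q$ at every visit $k\in J$.
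\end{prop}

\subsection{Two norms on sequences}

Let $J'=[a,b')\subset[-n,n]$. For a sequence $\gamma$ indexed by $J'$ and a
sequence $\varphi$ indexed by $[a,b']$, set
$$\|\gamma\|^2=\sum_{I\subset J'\text{ dyadic}}\Big|\sum_{k\in I}\gamma_k\Big|^2,
\qquad[\varphi]=\max|\varphi_k|+\|\nabla\varphi\|,$$
where $(\nabla\varphi)_k=\varphi_{k+1}-\varphi_k$. Thus $\|\nabla\varphi\|$ is
the $\ell^2$ norm of the increments of $\varphi$ across the dyadic intervals.
In particular $[\varphi\varphi']\leq[\varphi][\varphi']$. Also
$[\Phi\circ\varphi]\leq C[\varphi]$ if $\Phi$ is Lipschitz and $\Phi(0)=0$.

\begin{lemm}\label{l.young}
If $\varphi_a=0$, then $[\varphi]\lesssim\|\nabla\varphi\|$. For all $\varphi$
and $\gamma$, one has $\|\varphi\gamma\|\lesssim[\varphi]\,\|\gamma\|$.
\end{lemm}

\begin{proof}
Any subinterval of $J'$ is a disjoint union of $O(\log\xi)$ dyadic intervals.
This gives the first claim.

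Let $I\subset J'$ be dyadic, with first element $i$. For $k\in I$, the
difference $\varphi_k-\varphi_i$ is the sum of the increments of $\varphi$
across the left halves of the dyadic intervals $I'\subset I$ whose right half
contains $k$. By the Cauchy--Schwarz inequality,
$$\Big|\sum_{k\in I}\varphi_k\gamma_k\Big|^2\leq
[\varphi]^2\sum_{I'\subset I\text{ dyadic}}\Big|\sum_{k\in I'}\gamma_k\Big|^2 .$$
Sum over $I$. Each $I'$ occurs $O(\log\xi)$ times.
\end{proof}

\subsection{The perturbed orbits}

Fix $J$ and $\nu$ as in Proposition~\ref{p.rank}, and let $\zeta\in\{1,i\}$.
Set
$$\kappa=\xi^{-1/2}Q^{-1/2},\qquad\psi=\frac\kappa\xi\re(\zeta G_0),\qquad
\tau'=\tau+\frac\nu{\xi|J|}.$$
Then $|\tau'|\leq\tau_0$ and
$\|\psi\|_{C^s}\leq C\kappa\xi^{s-1}\leq\tau_0$. Let $V$ be the vector field
given by (P) for $g=f_{\tau'}\circ h_\psi$. We write $V(0)$ for its value at
the center of the flow box.

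For $u_a\in\{0,\pi\}$, the $g$-orbit of $z(a,L(a)+u_a/\xi)$ has the form
$$\tilde x_k=z(k,t_k),\qquad t_k=L(k)+u_k/\xi .$$
Since $Dh_\psi(V)=D\phi_\psi(V)+d\psi(V)X$ and $V$ is $g$-invariant, there are
$v\in T_zM$ and real numbers $\alpha_k$, with $\alpha_a=0$, such that
\begin{equation}\label{e.V}
V(\tilde x_k)=D_z(\phi_{t_k}\circ f^k)\,v+\alpha_kX(\tilde x_k).
\end{equation}
If we set $\bar u_k=u_a+\nu(k-a)/|J|$, the two sequences $u$ and $\alpha$
evolve by
\begin{align}
\nabla(u-\bar u)_k&=\kappa\re\big(\zeta G_0(\tilde x_k)\big),\label{e.u}\\
(\nabla\alpha)_k&=\kappa\re\Big(\zeta\Big(iG_0V^1+\frac1{\xi\sigma}
\sum_{l=1}^dG_{(l)}V^l\Big)(\tilde x_k)\Big).\label{e.alpha}
\end{align}
Here $(l)$ is the multi-index of $\partial/\partial y_l$.

\begin{lemm}\label{l.linear}
For $a\leq k\leq b$, one has $|u_k-\bar u_k|\leq1$ and
$$\big|\alpha_k-\kappa V^1(0)\re\big(i\zeta e^{iu_a}S_k^\nu\big)\big|
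\lesssim\xi^{-1/2}\sigma .$$
\end{lemm}

\begin{proof}
Let $b'\leq b$, and assume that
\begin{equation}\label{e.boot}
|u_k-\bar u_k|\leq1\quad\text{and}\quad|\alpha_k|\leq\sigma
\qquad\text{for }a\leq k\leq b'.
\end{equation}
This holds for $b'=a$. We use the norms associated with $J'=[a,b')$. Note that
$[\bar u]\leq C$.

\medskip
\noindent\emph{Moving the sums to the perturbed orbit.}
For $e\in\cB_{K_0}(J',L)$, set
$$\gamma^\beta_k=(G_\beta e)(k,L(k)),\qquad
\tilde\gamma_k^\beta=(G_\beta e)(k,t_k).$$
By the definition of $Q$, we have $\|\gamma^\beta\|\leq\sqrt Q$. Since $e$ is
constant on passages, Taylor's formula gives, for $|\beta|\leq1$,
$$\tilde\gamma_k^\beta=e^{iu_k}\sum_{j<P}\frac1{j!}
\Big(\frac{u_k}{\xi\sigma}\Big)^j\gamma_k^{\beta+j(1)}
+O\big((\xi\sigma)^{-P}\big).$$
The sequence of remainders has norm at most $Cn(\xi\sigma)^{-P}\leq C/\xi$. As
$u$ is bounded, $[u^je^{iu}]\leq C(1+[u])$. So Lemma~\ref{l.young} gives
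\begin{equation}\label{e.move}
\|\tilde\gamma^\beta-e^{iu}\gamma^\beta\|\lesssim\xi^{-4/5}(1+[u])\sqrt Q,
\qquad\|\tilde\gamma^\beta\|\lesssim(1+[u])\sqrt Q .
\end{equation}

\medskip
\noindent\emph{The position.}
Apply this with $e=1$ to \eqref{e.u}. Since $\kappa\sqrt Q=\xi^{-1/2}$, we get
$$[u-\bar u]\lesssim\xi^{-1/2}\big(1+[u-\bar u]\big).$$
For large $\xi$ it follows that $[u-\bar u]\lesssim\xi^{-1/2}$. Hence
$[u]\leq C$ and $[e^{iu}-e^{i\bar u}]\lesssim\xi^{-1/2}$.

\medskip
\noindent\emph{The vector.}
Let $e^l\in\cE$ be the $l$-th component of $D_z(\phi_t\circ f^k)v$ minus the
constant $V^l(0)$. When $\tilde x_k\in U$, equation \eqref{e.V} reads
\begin{equation}\label{e.split}
V^l(\tilde x_k)=V^l(0)+e^l(k,t_k)+\alpha_k\delta_{l1}.
\end{equation}
Suppose that $k\in J'$, $|t-L(k)|\leq K_0\xi^{-1/2}$ and
$z(k,t)\in B_{2\sigma}$. Then $(k,t_k)$ is on the same passage as $(k,t)$, and
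$\tilde x_k\in B_{3\sigma}$. Since $V$ is Lipschitz and
$|\alpha_k|\leq\sigma$, we get $|e^l(k,t)|\leq C\sigma$. In other words,
$$e^l/(C\sigma)\in\cB_{K_0}(J',L).$$

Now insert \eqref{e.split} in \eqref{e.alpha} and define $\varepsilon_k$ by
$$(\nabla\alpha)_k=\kappa V^1(0)\re\big(i\zeta e^{i\bar u_k}c_k\big)
+\varepsilon_k .$$
By \eqref{e.move} and Lemma~\ref{l.young}, the contributions to
$\|\varepsilon\|$ are bounded as follows, up to a common factor
$\lesssim\kappa\sqrt Q=\xi^{-1/2}$:
\begin{itemize}
\item $\sigma$ for the terms containing some $e^l$;
\item $[\alpha]$ for the terms containing $\alpha$;
\item $\xi^{-4/5}$ for the terms $(\xi\sigma)^{-1}G_{(l)}V^l(0)$;
\item $\xi^{-4/5}+\xi^{-1/2}$ for the replacement of $G_0(\tilde x_k)$ by
$e^{i\bar u_k}c_k$.
\end{itemize}
Thus $\|\varepsilon\|\lesssim\xi^{-1/2}(\sigma+[\alpha])$. The main term has
norm $\lesssim\xi^{-1/2}$, so $[\alpha]\lesssim\xi^{-1/2}(1+[\alpha])$. We
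conclude that
$$[\alpha]\lesssim\xi^{-1/2}\qquad\text{and}\qquad
\|\varepsilon\|\lesssim\xi^{-1/2}\sigma .$$

\medskip
In particular, the bounds in \eqref{e.boot} hold with $1/2$ and $\sigma/2$ in
place of $1$ and $\sigma$. A single step changes $u-\bar u$ and $\alpha$ by at
most $C\kappa$. So \eqref{e.boot} holds for $b'+1$ if $b'<b$, and by induction
it holds for $b'=b$. Summing the formula for $\nabla\alpha$ and using
Lemma~\ref{l.young} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.rank}]
We compare the two orbits given by $u_a=0$ and $u_a=\pi$, and mark the second
with a prime. They are orbits of the same map $g$, with the same field $V$. At
a visit $k\in J$, the points $\tilde x_k$ and $\tilde x_k'$ come from the same
passage as $x_k$, and they are at distance $O(1/\xi)$ from each other. Let
$e\in\cE$ be the first component of $D_z(\phi_t\circ f^k)(v-v')$. By
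\eqref{e.V},
$$e(k,L(k))+\alpha_k-\alpha_k'=V^1(\tilde x_k)-V^1(\tilde x_k')=O(1/\xi).$$
The main terms of $\alpha_k$ and $\alpha'_k$ in Lemma~\ref{l.linear} are
opposite. Dividing by $2\kappa V^1(0)\geq\kappa$, we obtain
$$\Big|\re(i\zeta S_k^\nu)+\frac{e(k,L(k))}{2\kappa V^1(0)}\Big|
\lesssim\frac{\xi^{-1/2}\sigma+\xi^{-1}}\kappa\lesssim\sigma\sqrt Q .$$
The two choices $\zeta=1$ and $\zeta=i$ give the imaginary part and the real
part of $S_k^\nu$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.break}}

For $\ell>0$, let $\mathcal M(\ell)$ be the maximum of $|\sum_{k\in J}c_k|$
over the intervals $J\subset[-n,n]$ with at most $\ell$ elements. It vanishes
for $\ell<1$. Let $\eta=\xi^{-1/(100D)}$.

\begin{lemm}\label{l.descent}
For every $\ell$, one has
$\mathcal M(\ell)\leq D\,\mathcal M(\eta\ell)+C\xi^{-1/20}\sqrt Q$.
\end{lemm}

\begin{proof}
Let $J=[a,b)$ have at most $\ell$ elements. The $D+1$ elements $e_\nu$ given by
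Proposition~\ref{p.rank} satisfy a relation $\sum a_\nu e_\nu=0$ with
$\sum|a_\nu|^2=1$. Set $\Pi(x)=\sum a_\nu e^{i\nu x}$. Then
\begin{equation}\label{e.small}
\Big|\sum_{a\leq j<k}\Pi\Big(\frac{j-a}{|J|}\Big)c_j\Big|\lesssim\sigma\sqrt Q
\end{equation}
at every visit $k\in J$. The terms $c_j$ vanish except at visits, and
$|c_j|\leq1\leq\sigma\sqrt Q$. So \eqref{e.small} holds for all $k\in[a,b]$.

The function $\Pi$ is a normalized polynomial of degree at most $D$ in
$e^{ix}$. Factoring it, we see that $|\Pi|\geq c\eta^D$ on $[0,1]$ outside at
most $D$ intervals of length $\eta$. On each complementary interval, the
supremum and the total variation of $1/\Pi$ are at most $C\eta^{-2D}$. By
\eqref{e.small} and summation by parts, the sum of the $c_j$ over the
corresponding part of $J$ is
$$\lesssim\eta^{-2D}\sigma\sqrt Q\leq\xi^{-2/25}\sqrt Q .$$
The rest of $J$ is a disjoint union of at most $D$ intervals, each with at most
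$\eta\ell+1$ elements. Each contributes at most $\mathcal M(\eta\ell)+1$.
\end{proof}

Since $2n+1\leq\xi^C$, a bounded number of applications of
Lemma~\ref{l.descent} gives
$$|S(L)|\leq\mathcal M(2n+1)\leq C\xi^{-1/20}\sqrt Q .$$
For large $\xi$, this contradicts Proposition~\ref{p.resonant}. Hence (P)
cannot hold. This proves Theorem~\ref{t.break}, and with it the main theorem.
\qed

\subsection{Open questions}\label{ss.questions}

Our perturbations preserve the orbits of $X$ exactly. This is what allows us to
follow them for a long time with no information on the transverse dynamics. A
commuting diffeomorphism close to the identity provides only an approximate
flow, and the argument does not apply to it.

\begin{ques}
Is the centralizer of a $C^\infty$-generic diffeomorphism totally disconnected?
Is it discrete?
\end{ques}

Sliding along the orbits of $X$ does not preserve volume in general, so the
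conservative case also requires a different idea.

\begin{ques}
Does a $C^\infty$-generic volume-preserving diffeomorphism, in dimension at
least $3$, preserve no non-zero smooth vector field?
\end{ques}

\end{document}
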